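\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Three exponentials classify the entire hexagonal circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hexagonal circle packings are an integrable system, with the discrete
Cauchy-Riemann equation as a Lax pair. We solve its inverse spectral problem.
This parametrizes, one to one and without any growth assumption, all the entire
hexagonal packings of the Riemann sphere.
\end{abstract}

\section{Introduction}
Hexagonal circle packings are Thurston's discrete model of conformal
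maps~\cite{RS}. We consider them on the Riemann sphere, in the setting
of~\cite{HS,BH}. The circles are indexed by the triangular lattice
$\Lambda=\Z^3/\Z\one$, $\one=e_1+e_2+e_3$, drawn with $e_1,e_2,e_3$ at the angles
$0,2\pi/3,4\pi/3$. Each circle touches its six neighbors, which form a closed
chain winding once around it. Other circles may overlap. A packing defined on all
of $\Lambda$ is called \emph{entire}. It is the discrete counterpart of a locally
univalent meromorphic function on $\C$.

Every edge carries a M\"obius invariant $x>0$. When its point of tangency is sent
to infinity, the four other points of tangency of the two adjacent faces form a
rectangle, and $x$ is its aspect ratio ($\sqrt3$ for the regular packing). Let
$x_k(v)$ be the value on $[v-e_k,v]$ and $x'_k(v)=x_k(v+e_k)$. Throughout,
$(i,j,k)$ is a cyclic permutation of $(1,2,3)$. By
\cite[Lemma~3.1, Prop.~3.2]{BH}, entire packings modulo M\"obius transformations
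correspond bijectively to positive solutions of the He-Schramm equations
$x_1+x_2+x_3=x_ix_jx'_k$ and $x'_1+x'_2+x'_3=x'_ix'_jx_k$, that is, of
\begin{equation}\label{eq:HS}
 x'_k=\lambda\,x_k\quad(k=1,2,3),\qquad \lambda=\frac{x_1+x_2+x_3}{x_1x_2x_3}.
\end{equation}
From now on a \emph{packing} means such a solution on $\Lambda$. Those with
$x_1,x_2,x_3$ constant are the Doyle spirals, the regular packing included
\cite[Thm.~4.2]{BH}.

Bobenko and Hoffmann raised two questions~\cite{BH,BH2}. Is
Eq.~\eqref{eq:HS} integrable, as the equations of Schramm's square grid patterns
are? And, following Doyle, which packings are entire? They showed that the
conformally symmetric ones ($\lambda\equiv1$) are spirals. For packings in the
plane, the same conclusion was reached for univalent packings~\cite{RS}, for
coherent ones~\cite{BDS}, and, by Hua and Zhou, under a lower bound on the ratio
of adjacent radii in one direction~\cite{HZ}. On the square grid, Schramm
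found an infinite dimensional space of entire patterns in the sphere~\cite{S}.

We answer both questions by means of the linear theory of discrete holomorphy.
Consider on $\Z^3$ the equation
\begin{equation}\label{eq:CR}
 f(n+e_i)-f(n+e_j)=x_k(n)\,\bigl(f(n)+f(n+e_i+e_j)\bigr).
\end{equation}
It says that $\ii^{|n|}f$, where $|n|=n_1+n_2+n_3$, satisfies the discrete
Cauchy-Riemann equation with weights $x$. Together with $f(n+\one)=f(n)/z$, it is
a Lax pair for Eq.~\eqref{eq:HS}, with spectral parameter $z$
(Theorem~\ref{th:Lax}). For a spiral the weights are critical, and one recovers
the discrete exponentials, which Mercat showed to form a basis on convex critical
maps~\cite{M}. Every other packing has three distinguished exponentials of its
own. They form a basis (Theorem~\ref{th:Basis}), and their pairings determine the
packing.

Call a packing \emph{positive} if $\lambda>1$ at every vertex. Its \emph{spectral
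data} are the limits, for $k=1,2,3$ and $\ell\in\Z$,
\begin{align*}
 \alpha^k_\ell&=\lim_{m\to\infty}x_j(m e_k+\ell e_i),\\
 \gamma_k&=\lim_{R\to\infty}\sum_{s\ge1}
 \left(\frac1{x_i(se_i-Re_k)}+\frac1{x_j(se_j-Re_k)}\right).
\end{align*}
Three nonincreasing sequences $\alpha^k:\Z\to[0,\infty]$ and three numbers
$\gamma_k\ge0$ are \emph{admissible} if, for each $k$ and all large $R$,
\begin{equation}\label{eq:Mass}
 M_k(R):=\gamma_k+\sum_{\ell>R}\alpha^i_\ell+\sum_{\ell<-R-1}\frac1{\alpha^j_\ell}
 \quad\text{is finite and nonzero.}
\end{equation}

\begin{theo}\label{th:Main}
An entire hexagonal packing is a Doyle spiral, or is positive, or becomes positive
after the relabeling $v\mapsto-v$. The spectral data of a positive packing exist,
and they define a bijection from the positive packings, modulo M\"obius
transformations, onto the admissible data.
\end{theo}

Thus the limits of the invariants along the lattice lines do not determine a
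packing. Exactly three more numbers are needed.

Sec.~\ref{sec:Int} sets up the Lax pair. In Sec.~\ref{sec:Mono} we prove that
$\lambda-1$ has a constant sign, and that a positive packing splits at infinity into
three sectors. Sec.~\ref{sec:Exp} attaches an exponential to each sector, computes
their pairings and proves that they form a basis. The inverse problem is solved in
Sec.~\ref{sec:Proof}. Two consequences are collected in the appendix.

Several ingredients have classical models. That Eq.~\eqref{eq:CR} is consistent
around a cube under the star-triangle relation, a form of Miwa's equation, is
known~\cite{K,BMS}. The observation here is that Eq.~\eqref{eq:HS} is its
stationary reduction. Prop.~\ref{pr:Sign} imitates the Tait-Kneser theorem on
nested osculating circles, with the conformally symmetric packings of~\cite{BH} in
place of circles. The three exponentials are modeled on the recessive solutions of
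Airy's equation~\cite{Si}, and their pairings turn out to be generating functions
of totally positive sequences, as classified by Edrei~\cite{E}. Uniqueness is a
Wiener-Hopf argument, and existence starts from Perron's method with a critical
constant, as in weak KAM theory. The only results on packings that we assume are
the two quoted above from~\cite{BH} with their numbers.

\section{Integrability}\label{sec:Int}
\subsection{Flowers}
Write $c=1/x$ on every edge, so that $\lambda=c_1c_2+c_2c_3+c_3c_1$. At each vertex
of a packing, the numbers
\[
 p_k=\frac{x_k}{x_1+x_2+x_3}=\frac{c_ic_j}{\lambda}=c_ic'_j=c'_ic_j
\]
are positive with sum $1$, and
\begin{equation}\label{eq:Sum}
 (1-p_k)\,x'_k=c_i+c_j,\qquad (1-p_k)\,x_k=c'_i+c'_j .
\end{equation}
The \emph{square} $(n,n+e_i,n+e_i+e_j,n+e_j)$ projects onto two faces of $\Lambda$,
whose common edge carries $x_k(n)$. Since $p_i,p_j<1$,
\begin{equation}\label{eq:Side}
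 c<x_k(n)\quad\text{on each of the four sides of this square.}
\end{equation}
The coordinate $y_k=n_i-n_j$ labels the lattice lines of direction $e_k$. We
write $(m,\ell)$ for $me_1+\ell e_2$, and $d=(1,1)$.

\subsection{Lax pair}
For $z\in\C^*$, let $E_z$ be the space of solutions of Eq.~\eqref{eq:CR} with
$f(n+\one)=f(n)/z$. Each equation transfers the three values of $f$ on a face of
$\Lambda$ to an adjacent face, by an invertible matrix. Hence $\dim E_z\le3$, with
equality when this connection is flat.

\begin{theo}\label{th:Lax}
Let $x$ be a positive function on the edges of $\Lambda$ and $z\in\C^*$. Then
$\dim E_z=3$ if and only if $x$ is a packing.
\end{theo}
\begin{proof}[Proof \ref{th:Lax}]
Flatness at $n$ means that the equations of the six edges at $n$ have a three
dimensional space of solutions. Put $f=f(n)$, $f_k=f(n+e_k)$. The incoming edges give
\begin{equation}\label{eq:In}
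 f(n+e_i+e_j)=c_k(f_i-f_j)-f .
\end{equation}
With $p_k=c_ic_j/\lambda$, the outgoing edges then give
\[
 \lambda\,\frac{x_k}{x'_k}\Bigl(f_k-\sum_l p_lf_l\Bigr)-f_k=\frac fz,\qquad k=1,2,3 .
\]
This system has rank one exactly when its three left sides are the same linear
form, that is, when $\lambda x_k/x'_k=1$ for all $k$.
\end{proof}

For a spiral, $x_k=\tan(t_i-t_j)$ for suitable $t_1,t_2,t_3$, and
$f(n)=\prod_k\tan(t+t_k)^{n_k}$ solves Eq.~\eqref{eq:CR}. Here $\ii^{|n|}f$ is
the discrete exponential of~\cite{M} with parameter $-e^{-2\ii t}$, for the
rhombus sides $2e^{-2\ii t_k}$.

\subsection{Duality}
Put $z^*=-1/z$. For $f\in E_z$ and $g\in E_{z^*}$, consider the $1$-form equal to
$(-1)^{|n|}\bigl(f(n)g(n+e_k)-f(n+e_k)g(n)\bigr)$ on the edge $(n,n+e_k)$. It is
closed by Eq.~\eqref{eq:CR} and invariant under translation by $\one$. Its
integral $\langle f,g\rangle=-\langle g,f\rangle$ from $n$ to $n+\one$ is therefore
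independent of $n$. If the indices $0,1,2$ denote values at $n$, $n+e_a$,
$n+e_a+e_b$, with $a\ne b$, then
\begin{equation}\label{eq:Pair}
 (-1)^{|n|}\langle f,g\rangle=(f_0,f_1,f_2)\,J\begin{pmatrix}g_0\\g_1\\g_2\end{pmatrix},
 \qquad J=\begin{pmatrix}0&1&-1/z\\-1&0&-1\\-z&1&0\end{pmatrix},
\end{equation}
and $\det J=z+1/z$.

\section{Monotonicity}\label{sec:Mono}
\subsection{Sign}
Let $\theta=\arctan x\in(0,\pi/2)$ on every edge. For positive $a,b,c$, the number
$\arctan a+\arctan b+\arctan c-\pi$ has the sign of $abc-a-b-c$. So at each vertex
the six numbers
\[
 b_k^+=\pi-\theta_i-\theta_j-\theta'_k,\qquad b_k^-=\theta'_i+\theta'_j+\theta_k-\pi
\]
all have the sign of $\lambda-1$.

For a face $T$, let $\theta_l(T)$ and $y_l(T)$ be the values of $\theta$ and $y_l$
on its side of direction $e_l$. Put $\sigma(T)=\pm(\sum_l\theta_l(T)-\pi)$, with the
sign $+$ when the $e_l$ run counterclockwise around $T$. Let $T$ and $\tilde T$ be
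the faces to the left and to the right of the edge from $v$ to $v'=v+e_k$. Then
$y_l(T)=y_l(\tilde T)-1$ for $l=i,j$, and substitution gives
\begin{equation}\label{eq:Jump}
\begin{aligned}
 \theta_i(T)-\theta_i(\tilde T)&=\theta'_i(v')-\theta_i(v)
   =\sigma(T)+b_k^+(v)=\sigma(\tilde T)+b_k^-(v'),\\
 \theta_j(T)-\theta_j(\tilde T)&=\theta_j(v)-\theta'_j(v')
   =\sigma(T)-b_k^-(v')=\sigma(\tilde T)-b_k^+(v).
\end{aligned}
\end{equation}

\begin{prop}\label{pr:Sign}
If a packing is not a spiral, then $\lambda>1$ everywhere or $\lambda<1$
everywhere.
\end{prop}
\begin{proof}[Proof \ref{pr:Sign}]
Suppose that $\{\lambda>1\}$ is neither empty nor all of $\Lambda$. A face has zero or
two edges with exactly one end in this set. Crossing such edges, with the set on
our left, we get a chain of faces $T_t$, $t\in\Z$. By Eq.~\eqref{eq:Jump},
$\sigma(T_t)$ is strictly decreasing, so the $T_t$ are distinct. Moreover $b_k^+(v)$
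and $b_k^-(v')$ have weakly opposite signs on each crossed edge. Hence, for each $l$,
\[
 \theta_l(T_{t+1})-\theta_l(T_t)=-s_t\,\bigl(y_l(T_{t+1})-y_l(T_t)\bigr)
\]
with some $s_t$ between $\sigma(T_t)$ and $\sigma(T_{t+1})$. On one half of the
chain, $s_t$ has a constant sign and $1/|s_t|$ decreases towards infinity. As
$\theta_l$ is bounded, Abel summation shows that $y_l$ is bounded on this half, for
$l=1,2,3$. This is impossible for distinct faces.

The relabeling $v\mapsto-v$ inverts $\lambda$, so $\{\lambda<1\}$ is also empty or
everything. If $\lambda\equiv1$, Eq.~\eqref{eq:Jump} shows that $\sigma$ is constant
and that $\theta_l$ is an affine function of $y_l$. Being bounded, it is constant.
\end{proof}

This is the first assertion of Theorem~\ref{th:Main}. Until the end of
Sec.~\ref{sec:Exp} the packing is positive. Thus \emph{$x_k$ increases, and $c_k$
decreases, in the direction $e_k$}.

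\subsection{Sectors}
Call $n\in\Z^3$ \emph{reduced} if $\min_k n_k=0$.

\begin{prop}\label{pr:Cone}
Let $n\to\infty$ be reduced. If $n_k/|n|$ stays away from $0$, then $c_k(n)\to0$.
If $n_i/|n|$ and $n_j/|n|$ stay away from $0$, then $x_k(n)\to0$.
\end{prop}
\begin{proof}[Proof \ref{pr:Cone}]
On each face $T$ of the plane $\R^3/\R\one$ define the affine map
\[
 a_l(n)=\theta_l(T)-\sigma(T)\,\bigl(y_l(n)-y_l(T)\bigr),\qquad l=1,2,3 .
\]
Then $\sum a_l=\pi$, and $(a(n)-a(n'))\cdot(n-n')=0$ within a face. From $\tilde T$
to $T$, the direction in which $y_k$ increases, $a$ jumps by $b\,(e_i-e_j)$. By
Eq.~\eqref{eq:Jump}, $b$ varies along the edge from $b_k^+(v)>0$ to $b_k^-(v')>0$.
Therefore $a$ is monotone:
\begin{equation}\label{eq:Mono}
 (a(n)-a(n'))\cdot(n-n')\ge0 .
\end{equation}
The six limits of $a$ at a vertex $v$ are the corners of the hexagon
$H_v=\{\sum a_l=\pi,\ \theta_l(v)\le a_l\le\theta'_l(v)\}$, whose sides have lengths
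$\sqrt2\,b_l^\pm(v)$. By convexity, Eq.~\eqref{eq:Mono} still holds if $a(v)$ is any
point of $H_v$.

Call \emph{tiles} the hexagons $H_v$ and the equilateral triangles $a(T)$. They lie
in the triangle $\Delta=\{a\in(0,\pi/2)^3:\sum a_l=\pi\}$. Their interiors are
disjoint: if $a(n)=a(n')$ were interior to two tiles, moving $a(n)$ slightly in the
direction $n'-n$ would contradict Eq.~\eqref{eq:Mono}.

Let $\Delta_\delta$ be the part of $\Delta$ at distance at least $\delta$ from the
boundary, with $\delta$ so small that $H_0\subset\Delta_{3\delta}$. A tile meeting
$\Delta_\delta$ satisfies $\mathrm{diam}^2\le C_\delta\,\mathrm{area}$. Indeed, for
such a hexagon the three widths $\theta'_k-\theta_k=b_i^++b_j^-$ are all comparable
to $\min(1,\log\lambda)$, so it has two nonparallel sides comparable to its diameter.

Let $\Gamma_R$ be the lattice hexagon of radius $R$, and $K_R$ the union of the
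$O(R)$ tiles of the vertices and faces meeting $\Gamma_R$. Let $L_R$ be the sum of the
diameters of those which meet $\Delta_\delta$. By the Cauchy-Schwarz inequality,
$\sum L_R^2/R<\infty$, so $\inf L_R=0$. The set $K_R$ is connected. It contains
$H_{\pm Re_1}$, so its diameter is at least $\theta'_1(0)-\theta_1(0)$. Hence $K_R$
misses $\Delta_{2\delta}$ when $L_R$ is small enough. Fix such an $R$.

Mollify $a$ at a small scale. The result $\hat a$ is monotone, and $\hat a(0)$ is
close to $H_0$. The curve $\hat a(\Gamma_R)$ is close to $K_R$, because the jump
segments of an edge lie in the union of the collinear sides of the four tiles
adjacent to it. By monotonicity this curve winds once around $\hat a(0)$, hence
around every $\xi\in\Delta_{3\delta}$. So $\hat a$ takes the value $\xi$ inside
$\Gamma_R$. Letting the scale tend to zero, and since $\delta$ is arbitrary, we find
for every $\xi\in\Delta$ a constant such that
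\[
 (a-\xi)\cdot n\ge-C_\xi\qquad\text{for all }n\in\Z^3,\ a\in H_n .
\]
If $n_3=0$ and $n_1,n_2\ge0$, take $\xi$ near $(\pi/2,\pi/2,0)$ and $a\in H_n$ with
$a_1=\theta_1(n)$. This gives $n_1\arctan c_1(n)=o(|n|)$. By symmetry the first
assertion follows, and the second is a consequence of Eq.~\eqref{eq:Sum}.
\end{proof}

\section{Exponentials}\label{sec:Exp}
\subsection{Definition}
We construct the objects of index $3$ in the plane $n_3=0$, which we identify with
$\Lambda$, and often omit this index. Those of indices $1$ and $2$ are obtained by
cyclic permutation.

A \emph{staircase} is a path $(n^t)$ whose steps are alternately $e_1$ and $e_2$.
Let $\epsilon_t$ be the value of $c$ on the step $[n^t,n^{t+1}]$, with the sign $-$
for $e_1$ and $+$ for $e_2$. By Prop.~\ref{pr:Cone}, $\epsilon_t\to0$ as
$t\to\infty$. For $f\in E_z$ and $f_t=f(n^t)$, Eq.~\eqref{eq:CR} at $n^{t+2}$ reads
\begin{equation}\label{eq:Rec}
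 f_{t+1}+zf_{t+2}=\epsilon_{t+1}(f_t-zf_{t+3}).
\end{equation}
This identifies $E_z$ with the solutions of the recurrence. Define $A$ by $A(0)=1$ and
\begin{equation}\label{eq:A}
 A(n+e_1)=c_2(n+d)A(n),\qquad A(n+e_2)=-c_1(n+d)A(n).
\end{equation}
Both ways around a square give $A(n+d)=-p_3(n+d)A(n)$. On a staircase
$A_{t+1}=\epsilon_{t+1}A_t$. For $\chi=f/A$ and $q_t=\chi_t/\chi_{t+1}$, the
recurrence becomes
\begin{align}
 \chi_t&=\chi_{t+1}+z\epsilon_{t+2}\,(\chi_{t+2}+\epsilon_{t+1}\epsilon_{t+3}\chi_{t+3}),
 \label{eq:Chi}\\
 q_t&=1+\frac{z\epsilon_{t+2}}{q_{t+1}}
 \Bigl(1+\frac{\epsilon_{t+1}\epsilon_{t+3}}{q_{t+2}}\Bigr).\label{eq:Ric}
\end{align}

\begin{lemma}\label{le:Line}
The elements of $E_z$ which decay faster than any exponential along every staircase
form a line $\mathcal L_3(z)$. If $|\epsilon_t|\le\frac12$ and
$|z\epsilon_t|\le\frac1{100}$ for $t>t_0$, then their ratios $q_t$, $t\ge t_0$, are
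holomorphic in $z$, including at $z=0$, and satisfy $|q_t-1|\le\frac12$.
\end{lemma}
\begin{proof}[Proof \ref{le:Line}]
Under these bounds, the right side of Eq.~\eqref{eq:Ric} is a contraction, for the
supremum norm, of the set of sequences with $|q_t-1|\le\frac12$. Its fixed point
gives a solution with the required decay on the given staircase.

If there were two independent ones, a nonzero combination would vanish at any
prescribed $t_1$. Let $\eta=1/(4+4|z|)$, and take $t_1$ such that
$|\epsilon_t|\le\eta/4$ for $t>t_1$. By Eq.~\eqref{eq:Rec}, the finite number
$\sup_{t>t_1}\eta^{-t}|f_t|$ is at most $\frac34$ of itself, so $f=0$, a
contradiction.

Finally, Eq.~\eqref{eq:CR} for $k=3$ expresses $f$ on a line of direction $d$ through
its values on the two previous lines, on either side. The coefficients $x_3$ decrease
along the line, so the decay passes from one staircase to all.
\end{proof}

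By Eq.~\eqref{eq:Ric}, every $q_t$ is holomorphic near $z=0$, where
$q_t=1+z\epsilon_{t+2}(1+\epsilon_{t+1}\epsilon_{t+3})+O(z^2)$. The $q_t$ of all the
staircases are ratios of a single function. Hence there is a real function $h=h_3$,
unique up to a constant, such that on every staircase
\begin{equation}\label{eq:h}
 h(n^t)-h(n^{t+1})=\epsilon_{t+2}\,(1+\epsilon_{t+1}\epsilon_{t+3}).
\end{equation}
\emph{It is strictly increasing in $n_1$ and strictly decreasing in $n_2$.} With
$u=n+d$, we have $h(n+e_1)-h(n)=p_2x_3(u)+p_3(u)\,c'_2(u+e_1)$. So
Eq.~\eqref{eq:Side} and symmetry give
\begin{equation}\label{eq:hBound}
 |h(n+e_a)-h(n)|\le(1-p_a(u))\,x_3(u),\qquad a=1,2 .
\end{equation}

\subsection{Mass}
Our next goal is to bound $h$ on a quadrant $\cQ_R=\{n_1,n_2\ge R\}$.

\begin{lemma}\label{le:Ric}
Fix $z\notin\R$ and $K$. Suppose that for $t\ge1$ we have $|\epsilon_t|\le\delta$ on
the steps of one direction and $|\epsilon_t|\le K$ on the others. If $\delta$ is small,
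a nonzero element of $\mathcal L_3(z)$ has no zero for $t\ge0$. Moreover
$q_t=1+O(\delta)$ on the steps of the first kind, and
$q_t=1+z\epsilon_{t+2}(1+O(\delta))$ on the others.
\end{lemma}
\begin{proof}[Proof \ref{le:Ric}]
Let $\eta=\min_{\epsilon\in\R}|1+z\epsilon|\in(0,1]$. For large $t$, $|q_t|\ge\eta/2$.
If this holds at $t+1$ and $t+2$, then Eq.~\eqref{eq:Ric} gives the stated estimate at
$t$, with constants depending only on $z$ and $K$. Hence it holds at $t$.
\end{proof}

\begin{lemma}\label{le:Pair}
Fix $z\notin\R$ and nonzero $f\in\mathcal L_3(z)$, $g\in\mathcal L_2(z^*)$. Let
$v=(m,\ell)$ with $m\to\infty$, $\ell=o(m)$, and $x_2(v)$, $c'_2(v)$ bounded. Put
$P=v-e_1$ and $P'=P-e_3$. Then $f(P)g(P')\ne0$ for large $m$, and
\begin{equation}\label{eq:PairAs}
 \langle f,g\rangle=(-1)^{|P|}f(P)\,g(P')\,\bigl(1+z\,c'_2(v)+o(1)\bigr).
\end{equation}
Moreover, for $0\le s\le2m$, Lemma~\ref{le:Ric} applies with $c_1\le\delta=o(1)$ to
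the staircases of index $3$ leaving $P+se_2$ by a step $e_2$, and to those of index $2$
leaving $P'+se_3$ by a step $e_3$.
\end{lemma}
\begin{proof}[Proof \ref{le:Pair}]
On all these staircases, and on the one leaving $P$ by a step $e_1$, $c_1\to0$
uniformly by Prop.~\ref{pr:Cone}. By Eq.~\eqref{eq:Sum} at $v+e_2$, $x_3(P)$ is
bounded. By Eq.~\eqref{eq:Side} and monotonicity, $c_2<x_3(P)$ on the sides of the
squares at $P+td$, $t\ge0$, and on their translates in the direction $e_2$. In the
same way $c_3<x_2(v)$ on the steps $e_3$ of the staircases of index $2$, the initial
step excepted. So Lemma~\ref{le:Ric} applies.

Now use Eq.~\eqref{eq:Pair} at $P,v,v+e_2$. We have $f_1=(c'_2(v)+o(1))f_0$ and
$f_2=o(f_0)$. Since $v+e_2=P'+\one$, we have $g_2=-z\,g(P')$. On the staircase
$P',P,v,\dots$ the factor $\epsilon_1=c_1(v)$ tends to $0$, so $g_0$ and $g_1$ are
$o(g_2)$. The main term $-(f_1+f_0/z)\,g_2$ gives Eq.~\eqref{eq:PairAs}.
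\end{proof}

\begin{lemma}\label{le:Gap}
For $0<r<1$ there are $\eta,C>0$, independent of the packing, with the following
property. Suppose that $x_2x_3\le r^2$ and $x_2x_3(1-p_1)\le\eta$ at $v$. Then on the
half-lines of direction $e_1$, the variation of $h_3$ from $v-e_2$ is at most
$Cx_3(v)$, and the variation of $h_2$ from $v-e_3$ is at most $Cx_2(v)$.
\end{lemma}
\begin{proof}[Proof \ref{le:Gap}]
Let $v_s=v+se_1$ and $\eta_s=1-p_1(v_s)$. Note that
$1-p_1=c_1(c'_2+c'_3)=c'_1(c_2+c_3)$. By Eq.~\eqref{eq:Side},
$c'_2(v_{s+1})<x_3(v_s)$ and $c'_3(v_{s+1})<x_2(v_s)$. Therefore
\[
 \eta_{s+1}\le x_2(v_s)x_3(v_s)\,\eta_s,\qquad
 x_a(v_{s+1})\le\frac{x_a(v_s)}{1-\eta_{s+1}}\quad(a=2,3).
\]
Choose $\eta$ with $\prod_{s\ge0}(1-r^s\eta)\ge\sqrt r$. By induction,
$\eta_{s+1}\le r^s\eta$ and $x_a(v_s)\le x_a(v)/\sqrt r$. It remains to sum
Eq.~\eqref{eq:hBound}.
\end{proof}

\begin{prop}\label{pr:Mass}
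The function $h$ is bounded on $\cQ_N$ for some $N$.
\end{prop}
\begin{proof}[Proof \ref{pr:Mass}]
For large $m$, let $v=(m,\ell)$ be the vertex with $c_2(v)>1\ge c'_2(v)$. By
Prop.~\ref{pr:Cone} it exists and $\ell=o(m)$. Call $P_1,P'_1$ the points of
Lemma~\ref{le:Pair}, and define $P_2,P'_2,P_3,P'_3$ by cyclic permutation.

Fix $z=e^{\ii\pi/4}$ and nonzero $f^k\in\mathcal L_k(z)$, $g^k\in\mathcal L_k(z^*)$.
Since $|z|=1$, the function $u_k=\log|f^k/g^k|$ descends to $\Lambda$. Dividing the
formulas~\eqref{eq:PairAs} for the nonzero constants $\langle f^3,g^2\rangle$ and
$\langle g^3,f^2\rangle$ gives $u_3(P_1)-u_2(P'_1)=O(1)$. We add the three cyclic
versions:
\begin{equation}\label{eq:Triple}
 [u_3(P_1)-u_3(P'_2)]+[u_1(P_2)-u_1(P'_3)]+[u_2(P_3)-u_2(P'_1)]=O(1).
\end{equation}
The half-line from $P_1$ in the direction $e_2$ and the half-line from $P'_2$ in the
direction $e_1$ meet after $m+o(m)$ steps. By Lemmas~\ref{le:Ric} and~\ref{le:Pair},
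each of these steps lowers $u_3$ by
\[
 \log\left|\frac{q_0(z)}{q_0(z^*)}\right|
 =\frac12\log\frac{1+\sqrt2\,\epsilon+\epsilon^2}{1-\sqrt2\,\epsilon+\epsilon^2}
 +o(|\epsilon|).
\]
Here $\epsilon$ is the $\epsilon_2$ of the staircase beginning with that step. It is
bounded, positive on the first half-line and negative on the second. So the three
brackets in Eq.~\eqref{eq:Triple} are positive, and the first is at least a constant
times $\sum_{\ell<s\le m/2}c'_2(m,s)$. This sum is thus bounded independently of $m$.

Its terms decrease, so $c'_2(m,\ell+B)\le\frac12$ for a fixed integer $B$. Recall that
$c_2(m,\ell)>1$ and $c_2/c'_2=\lambda$. Hence some vertex $(m,s)$ with
$\ell\le s\le\ell+B$ has $\lambda\ge2^{1/(B+1)}$, $x_2<2$ and $c'_2\le1$. There,
$1-p_1=c_1(c'_2+c'_3)\le3c_1\to0$ and $x_2x_3=1/(\lambda p_1)$. So
Lemma~\ref{le:Gap} applies for large $m$.

By that lemma and its cyclic versions, $h_3$ is bounded on a half-line of direction
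$e_1$ and on one of direction $e_2$. Its monotonicity concludes the proof.
\end{proof}

\subsection{Spectral functions}
Let $M$ be the oscillation of $h$ on $\cQ_N$. By Eq.~\eqref{eq:h}, the sum of $c$ along
a row or a column of $\cQ_{N+1}$ is at most $M$. The terms decrease, so
\begin{equation}\label{eq:Small}
 c_1,\ c_2,\ x_3=O(1/R)\quad\text{on }\cQ_R .
\end{equation}
By Eq.~\eqref{eq:Ric}, the increment of $\log\chi-zh$ on an edge of $\cQ_R$ is then
$O(1/R)$ times that of $h$. These errors add up to $O(1/R)$ along the diagonal
staircase from $(R,R)$, and also along any row or column of $\cQ_R$. We can therefore
normalize an element of $\mathcal L_3(z)$ by
\begin{equation}\label{eq:Norm}
 \chi_3(n,z)=e^{z\,h_3(n)}\,\bigl(1+O(1/R)\bigr),\qquad n\in\cQ_R,\ R\to\infty .
\end{equation}
The constants depend only on $N$, $M$ and a bound for $|z|$. We call
\[
 \psi_3(n,z)=z^{-n_3}A_3(n)\,\chi_3(n,z),\qquad n\in\Z^3,
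\]
the \emph{exponential} of index $3$. By Lemma~\ref{le:Line} and
Eq.~\eqref{eq:Chi}, every $\chi_3(n,\cdot)$ is an entire function, equal to $1$ at
$z=0$.

The limits $h(\infty,\ell)$ and $h(m,\infty)$ exist by monotonicity, and so do the
finite limits $h^+=\lim h(\infty,R)\ge h^-=\lim h(R,\infty)$.

\begin{prop}\label{pr:Data}
The spectral data exist and are admissible. Moreover $\gamma_k=h_k^+-h_k^-$, and
$M_3(R)=h(\infty,R)-h(R,\infty)$ is the oscillation of $h$ on $\cQ_R$.
\end{prop}
\begin{proof}[Proof \ref{pr:Data}]
Along each row $c_1\to0$, so
$h(m,\ell-1)-h(m,\ell)=c'_2(m+1,\ell)(1+o(1))$. Thus $c'_2(m,\ell)$ tends to
$h(\infty,\ell-1)-h(\infty,\ell)\in[0,\infty]$ whenever $h(\infty,\ell)$ is finite. If
this limit is infinite, so are those for smaller $\ell$, since $c'_2$ decreases in
$\ell$. By Eq.~\eqref{eq:Sum}, $x_3(m,\ell)$ has the same limit as $c'_2(m,\ell)$. So
$\alpha^1$ exists, is nonincreasing, and
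$h(\infty,R)=h^++\sum_{\ell>R}\alpha^1_\ell$. In the same way
$h(R,\infty)=h^--\sum_{\ell<-R-1}1/\alpha^2_\ell$.

By Eqs.~\eqref{eq:h} and~\eqref{eq:Small}, the sum defining $\gamma_3$ is $1+o(1)$
times the oscillation of $h$ on $\cQ_{R-1}$. So $\gamma_3=h^+-h^-$. Finally
$M_3(R)\neq0$ because $h$ is strictly monotone.
\end{proof}

Write $\alpha=\alpha^1$, and choose $L$ with $\alpha_{L-1}>0$ and $\alpha_L<\infty$.
For $n=(m,\ell)$ and $m\to\infty$, we claim that
\begin{equation}\label{eq:Rows}
\begin{aligned}
 \chi_3(n-e_2,z)&\to e^{h_3^+z}\prod_{s\ge\ell}(1+\alpha_sz)&&(\ell\ge L),\\
 \chi_2(n-e_3,z)&\to e^{h_2^-z}\prod_{s<\ell}(1-z/\alpha_s)&&(\ell\le L).
\end{aligned}
\end{equation}
Indeed, suppose that $\chi_3$ is bounded on the rows $\ell$ and $\ell+1$. Two
applications of Eq.~\eqref{eq:Chi} give
$\chi_3(m,\ell-1)=(1+\alpha_\ell z)\chi_3(m,\ell)+o(1)$. Descend from the row $R$,
where Eq.~\eqref{eq:Norm} holds, and let $R\to\infty$. The second limit is proved in
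the same way, the steps $e_3$ carrying the sign $-$.

\begin{prop}\label{pr:Gram}
We have $\langle\psi_k(z),\psi_k(z^*)\rangle=0$. The spectral function
$\varphi_1(z)=\langle\psi_3(z),\psi_2(z^*)\rangle$ is given, with a constant
$C_1\ne0$, by
\begin{equation}\label{eq:Phi}
 \varphi_1(z)=C_1\,z^L\,e^{h_3^+z-h_2^-/z}
 \prod_{\ell\ge L}(1+\alpha^1_\ell z)\prod_{\ell<L}\Bigl(1+\frac1{\alpha^1_\ell z}\Bigr).
\end{equation}
The same holds for $\varphi_2$ and $\varphi_3$, defined by cyclic permutation.
\end{prop}
\begin{proof}[Proof \ref{pr:Gram}]
For the first assertion, evaluate Eq.~\eqref{eq:Pair} far along a staircase. For the
second, take $z\notin\R$ and insert Eq.~\eqref{eq:Rows} in Lemma~\ref{le:Pair} with
$v=(m,L)$. We get Eq.~\eqref{eq:Phi} with $\pm A_3(P)A_2(P')(1+o(1))$ in place of
$C_1$. Since $\varphi_1(z)$ is nonzero and independent of $m$, the factor
$\pm A_3(P)A_2(P')$ has a finite nonzero limit, which does not depend on $z$. The
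formula extends to $\C^*$ by continuity.
\end{proof}

\subsection{Basis}
\begin{theo}\label{th:Basis}
For $0<|z|\le1$, the exponentials $\psi_1(z),\psi_2(z),\psi_3(z)$ form a basis of
$E_z$.
\end{theo}
\begin{proof}[Proof \ref{th:Basis}]
Let $D(z)$ be the determinant of their values at $0,e_1,e_1+e_2$, and
$\Phi=\varphi_1\varphi_2\varphi_3$. The matrix of the pairings
$\langle\psi_a(z),\psi_b(z^*)\rangle$ has zero diagonal, and its other entries are the
$\varphi_k(z)$ and $-\varphi_k(z^*)$. Its determinant gives
\begin{equation}\label{eq:Det}
 (z+1/z)\,D(z)\,D(z^*)=\Phi(z)-\Phi(z^*).
\end{equation}
On the unit circle $\operatorname{Re}z^*=-\operatorname{Re}z$, and
\[
 |\Phi(z)|=C\,e^{(\gamma_1+\gamma_2+\gamma_3)\operatorname{Re}z}
 \prod_\beta(1+2\beta\operatorname{Re}z+\beta^2)^{1/2},
\]
where $\beta$ runs over the coefficients $\alpha$ and $1/\alpha$ of the
products~\eqref{eq:Phi}. By admissibility this is a strictly increasing function of
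$\operatorname{Re}z$, with positive derivative at $0$. So on the circle the right side
of Eq.~\eqref{eq:Det} vanishes only at $\pm\ii$, and simply. Thus $D\ne0$ there.

Suppose now that $D(z)=0$ with $0<|z|<1$. Then $\Phi(z)=\Phi(z^*)$. This value is not
zero, since the zeros of $\Phi$ are negative and $zz^*=-1$. So the limits
in~\eqref{eq:Rows} are not zero. Choose $g\ne0$ in $E_{z^*}$ orthogonal to the three
$\psi_k(z)$. For $f=\psi_k(z)$, Eq.~\eqref{eq:Pair} reads
\[
 (f_0+zf_1)\,g_2=z(f_0+f_2)\,g_1-z(f_1+zf_2)\,g_0 .
\]
Hence $g_2=(z+o(1))g_1+o(1)g_0$ wherever $f_1/f_0$ and $f_2/f_0$ tend to $0$.

Let $n=(m,\ell)$ with $m\to\infty$. By Eqs.~\eqref{eq:A} and~\eqref{eq:Rows}, this
applies to $\psi_3$ at $n-e_2,n,n+e_1$ if $\ell\ge L$, and to $\psi_2$ at
$n-e_3,n,n+e_1$ if $\ell\le L$. For fixed $R>|L|$, the numbers
$G_m=\max_{|\ell|\le R}|g(m,\ell)|$ therefore satisfy
$G_{m+1}\le(|z|+o(1))G_m+o(1)G_{m+1}$. So $g\to0$ on every half-line of direction
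$e_1$, and likewise for $e_2$ and $e_3$.

The same relation holds on $\cQ_R$ as $R\to\infty$. For $R$ large it gives
$|g(n+d)|\le\kappa\max(|g(n)|,|g(n+e_1)|)$ there, with $\kappa<1$. Thus $g\to0$ at
infinity on the three coordinate quarter-planes. Since $g(n+\one)=-z\,g(n)$, the same
is true on the whole octant $n_1,n_2,n_3\ge0$. But Eq.~\eqref{eq:In} implies
\[
 g(n)=-\sum_kp_k(n)\,g(n+e_i+e_j).
\]
Iterating this mean value property gives $g=0$ on the octant, hence everywhere, a
contradiction.
\end{proof}

\section{Proof of the main result}\label{sec:Proof}
After Props.~\ref{pr:Sign} and~\ref{pr:Data}, it remains to show that admissible data
come from exactly one positive packing.

\subsection{Uniqueness}
Take two positive packings with the same data, and normalize $h_k^-=0$ for both. By
Eq.~\eqref{eq:Phi} their spectral functions agree up to three constants. Multiplying
the exponentials $\tilde\psi_k$ of the second packing by complex constants, we make all
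the pairings agree.

Fix $n$. Let $\Psi(z)$ be the matrix whose columns are the values of
$\psi_3,\psi_1,\psi_2$ at $n$, $n+e_1$, $n+e_1+e_2$. Define $\tilde\Psi$ likewise, and
put $Y=\tilde\Psi\Psi^{-1}$. By Eq.~\eqref{eq:Pair},
\begin{equation}\label{eq:WH}
 Y(z)^{T}J(z)\,Y(z^*)=J(z).
\end{equation}
After multiplication of the columns by $z^{n_3},z^{n_1+1},z^{n_2+1}$, both $\Psi$ and
$\tilde\Psi$ are entire, and lower triangular and invertible at $z=0$. By
Theorem~\ref{th:Basis}, $Y$ is holomorphic and invertible on the closed unit disc,
with $Y(0)$ lower triangular. By Eq.~\eqref{eq:WH} it has no pole outside the disc
either.

Put $z=\tau^3$, $B=\operatorname{diag}(1,\tau,\tau^2)$ and $\hat Y=BYB^{-1}$. Then
$\hat Y$ is entire in $\tau$ and $\hat Y(0)$ is diagonal. Eq.~\eqref{eq:WH} becomes
\[
 \hat Y(\tau)^T(\tau S+\tau^{-1}S^{-1})\,\hat Y(-1/\tau)=\tau S+\tau^{-1}S^{-1},\qquad
 S=\begin{pmatrix}0&1&0\\0&0&1\\1&0&0\end{pmatrix}.
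\]
So $\hat Y$ is bounded at infinity, hence constant and diagonal. The same equation says
that any two of its diagonal entries have product $1$. Thus $Y=\pm I$.

Letting $z\to0$ in the first column and using Eq.~\eqref{eq:A}, we see that the two
packings have the same $c_1$ and $c_2$. By symmetry they have the same $c_3$.

\subsection{Geometric data}
Call data \emph{geometric} if $\gamma_k=0$ and each $\alpha^k$ is finite, positive,
strictly decreasing, and equal to $e^{-\ell-1/2}$ for large $|\ell|$.

\begin{prop}\label{pr:Geo}
Geometric data are the spectral data of a positive packing.
\end{prop}
\begin{proof}[Proof \ref{pr:Geo}]
For $w:\Lambda\to\R$ put $D_kw(v)=w(v+e_k)-w(v)$ and
$\Delta_kw(v)=D_kw(v)-D_kw(v-e_k)$. If $\log x_k=D_iD_jw$, then
$c_ic'_j=c'_ic_j=e^{\Delta_kw}$. So $x$ is a packing as soon as
\[
 F(w):=e^{\Delta_1w}+e^{\Delta_2w}+e^{\Delta_3w}=1 .
\]

\emph{Barriers.} Let $\omega$ be an even function on $\Z$ with second difference
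$-\log(2\cosh(y/2))$, and set
$W_0=\sum_k\bigl(\frac1{36}(2n_k-n_i-n_j)^3+\omega(y_k)\bigr)$. With $a_k=e^{n_k}$,
\[
 e^{\Delta_kW_0}=\frac{a_k^2}{(a_k+a_i)(a_k+a_j)},\qquad
 F(W_0)=1-\frac{2a_1a_2a_3}{\prod_k(a_i+a_j)}<1 .
\]
In the direction $e_k$, $D_kW_0$ decreases to a finite limit $g_0(y_k)$. The function
$g_0$ is even, with second difference $-1$. Choose $g_k$ with
$g_k(\ell+1)-g_k(\ell)=\log\alpha^k_\ell$. Then $g_k-g_0$ is constant near $+\infty$
and near $-\infty$, and the second differences of $g_k$ are at most some $-2\delta<0$.
For $\mu\in\R$ and reduced $n$ define
\[
 U_\mu(n)=W_0(n)+\sum_kn_k\,\bigl(g_k(y_k)-g_0(y_k)+\mu\bigr)-e^{-\delta|n|}.
\]
We claim that outside a finite set $U_\mu$ satisfies the conditions
\begin{equation}\label{eq:Super}
 F(W)\le1,\qquad D_kW\ge g_k(y_k)+\mu\quad(k=1,2,3).
\end{equation}
Beyond a fixed distance from the three half-axes $\mathbb N e_k$, the middle term is
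locally affine and the last one is concave, so $F(U_\mu)\le F(W_0)$. Within that
distance of $\mathbb N e_1$ and for $n_1$ large,
$\Delta_1U_\mu\le-C^{-1}e^{-\delta n_1}$, while $\Delta_2U_\mu$ and $\Delta_3U_\mu$ are
at most $C-2\delta n_1$. This gives the first condition. On each line $D_kU_\mu$ tends
to $g_k+\mu$ forwards and to $+\infty$ backwards. The second condition follows by
concavity.

\emph{A solution.} Let $\cS_\mu$ be the set of functions satisfying
Eq.~\eqref{eq:Super} everywhere. It is convex, and closed under minima, pointwise
limits and addition of constants. Its elements have $\Delta_kW<0$, so they satisfy the
second condition strictly. It contains $W_0$ for very negative $\mu$. Summing the
increments around a face bounds $\mu$, and each increment, from above. By compactness
there is a largest $\mu$ with $\cS_\mu\ne\emptyset$. We fix this value.

There is a vertex $v_0$ where $F(W)=1$ for all $W\in\cS_\mu$. Otherwise an average $W$
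of finitely many elements would have $F(W)<1$ on the exceptional set of $U_{\mu+1}$.
Then $(1-t)W+tU_{\mu+1}$ would belong to $\cS_{\mu+t}$ for small $t>0$.

Let $w$ be the least element of $\cS_\mu$ vanishing at $v_0$. If $F(w)<1$ at some
vertex, we could lower $w$ there. So $F(w)\equiv1$. For large $C$, the function
$\min(w,U_\mu+C)$ belongs to $\cS_\mu$ and vanishes at $v_0$. Hence
\begin{equation}\label{eq:Upper}
 w\le U_\mu+C .
\end{equation}
It follows that $D_kw$ decreases to exactly $g_k+\mu$, so the packing has the prescribed
limits $\alpha^k$. It is not a spiral. It does not have $\lambda<1$, since
Prop.~\ref{pr:Cone} would then make these limits infinite. So it is positive.

\emph{The numbers $\gamma_k$.} By Eqs.~\eqref{eq:Super} and~\eqref{eq:Upper},
\[
 \sum_{0\le m,\ell<R}\log x_3(m,\ell)=w(R,R)-w(R,0)-w(0,R)+w(0,0)\le-R^3/4
\]
for large $R$. As $x_3$ decreases in the direction $d$, some
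$(m,\ell)\in[R,2R]^2$ has $x_3\le e^{-R/4}$. By Eq.~\eqref{eq:Side} and
monotonicity, $c'_1(s,\ell)\le e^{-R/4}$ for $s\ge m$.

The excess $D_1w(s,\ell)-g_1(\ell)-\mu$ decreases to $0$. By Eq.~\eqref{eq:Upper} its sum
over $s\ge0$ is $O(R^3)$, so it is $O(1/R)$ at $s=R^4$. On $\cQ_R$ we have
$c'_1=p_2x_3\le1-p_1\le-\Delta_1w$. Therefore
\[
 \sum_{s\ge m}c'_1(s,\ell)\le R^4e^{-R/4}+O(1/R).
\]
The same bound holds for $c'_2$ along the column from $(m,\ell)$. By Eq.~\eqref{eq:h},
$\gamma_3\le h(\infty,\ell-1)-h(m-1,\infty)\to0$. By symmetry all the $\gamma_k$ vanish.
\end{proof}

\subsection{General data}
Let $(\alpha,\gamma)$ be admissible, and fix $N$ with all $M_k(N)$ finite. There are
geometric data $\alpha^{(\nu)}$ which tend to $\alpha$ termwise in $[0,\infty]$, with
$M_k^{(\nu)}(R)\to M_k(R)$ for all $R\ge N$. To build them, keep the terms with
$|\ell|\le\nu$, replacing $0$ and $\infty$ by very small and very large numbers. Append
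to $\alpha^i$ many very small terms of sum $\gamma_k$. Then perturb slightly to get
strict monotonicity, and complete with tails of negligible mass.

Consider the packings given by Prop.~\ref{pr:Geo}, with $h_k^{(\nu)}(0)=0$. The
estimates~\eqref{eq:Small} and~\eqref{eq:Norm} hold uniformly in $\nu$. Along a
subsequence, $x^{(\nu)}$ tends on every edge to some $\bar x\in[0,\infty]$. Put
$\bar c=1/\bar x$.

\begin{lemma}\label{le:NonDeg}
On every edge, $0<\bar x<\infty$.
\end{lemma}
\begin{proof}[Proof \ref{le:NonDeg}]
By Eq.~\eqref{eq:Small}, $\bar x$ is finite far back on each line. If it is infinite
somewhere, then $\lambda^{(\nu)}\to\infty$ at some vertex, and $\bar x$ vanishes on an
incoming edge there. So it is enough to exclude $\bar x_3(n)=0$. Moving in the direction
$d$, we may suppose that $n$ lies deep in the quadrant, where $p_3\le\frac12$. There,
Eqs.~\eqref{eq:Sum} and~\eqref{eq:Side} and monotonicity give $x_3(n+e_a)\le4x_3(n)$
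for $a=1,2$. Hence $\bar x_3$, $\bar c_1$ and $\bar c_2$ vanish on some $\cQ_R$, with
$R\ge N$. We shall prove that
\begin{equation}\label{eq:Vanish}
 h^{(\nu)}(\infty,R)-h^{(\nu)}(R,R)\to0 .
\end{equation}
With the symmetric statement for the column, this gives $M_3(R)=0$, contrary to
admissibility.

Let $\ell\le R$ be the least index such that $\bar c'_2(m,\ell)\to0$ as $m\to\infty$. It
exists by Eq.~\eqref{eq:Small} for the index $2$. By minimality, there are a constant $K$
and vertices $v=(m,\ell)$, with $m$ arbitrarily large, where $\bar x_2(v)\le K$. Since
$c'_1\le x_2$, the decreasing function $\bar c_1$ is eventually finite on this row. Since
$c'_1=c_1c'_2x_2$, it tends to $0$. By Eq.~\eqref{eq:Sum}, $\bar x_3(m,\ell)\to0$. Using
Eqs.~\eqref{eq:Side} and~\eqref{eq:Sum} alternately, we get $\bar x_3(m,s)\to0$ for every
$s\ge\ell$.

Take such a vertex $v$ with $m$ large. For large $\nu$, Lemma~\ref{le:Gap} applies at $v$
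with $r=\frac12$. With Eq.~\eqref{eq:hBound} it gives, for the $\nu$-th packing,
\[
 h(\infty,R)\le h(\infty,\ell-1)\le h(m,R)+Cx_3(v)+\sum_{s=\ell}^{R}x_3(m+1,s).
\]
For fixed $m$, $h^{(\nu)}(m,R)-h^{(\nu)}(R,R)\to0$. Letting $\nu\to\infty$ and then
$m\to\infty$ proves Eq.~\eqref{eq:Vanish}.
\end{proof}

\begin{proof}[End of proof \ref{th:Main}]
By the lemma, $\bar x$ is a packing with $\lambda\ge1$. By Eq.~\eqref{eq:Small} it is not
a spiral, so it is positive. The estimate~\eqref{eq:Norm} is uniform and characterizes
the exponentials. Hence those of $x^{(\nu)}$ converge to those of $\bar x$, and
$\varphi_k^{(\nu)}\to\bar\varphi_k$ locally uniformly on $\C^*$.

Choose $L$ with $\alpha^1_{L-1}>0$ and $\alpha^1_L<\infty$. In Eq.~\eqref{eq:Phi},
multiply the factors with $\ell>N$ by $e^{-\alpha^1_\ell z}$, and those with $\ell<-N-1$
by $e^{-1/(\alpha^1_\ell z)}$. For the $\nu$-th packing the formula becomes
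\[
 \varphi_1^{(\nu)}(z)=C_\nu\,e^{a_\nu z-b_\nu/z}\,\Pi_\nu(z).
\]
Here $\Pi_\nu$ is $z^L$ times the modified product, $a_\nu$ is the supremum of
$h_3^{(\nu)}$ on its quadrant $\cQ_N$, and $b_\nu$ is the infimum of $h_2^{(\nu)}$ on
its own. The coefficients in the tails of $\Pi_\nu$ are $O(1/|\ell|)$ uniformly. So
$\Pi_\nu$ converges to the product $\Pi$ formed with $\alpha^1$. Taking logarithmic
derivatives, we see that $a_\nu$ and $b_\nu$ have limits $a$ and $b$, and that
$\bar\varphi_1=Ce^{az-b/z}\,\Pi$.

The winding number of the function~\eqref{eq:Phi} on a circle $|z|=r$ free of zeros is
the least $\ell$ with $r\alpha^1_\ell<1$. These winding numbers determine the sequence.
So $\bar x$ has the prescribed $\alpha^1$, and likewise $\alpha^2$ and $\alpha^3$.
Comparing the exponential factors, we find that the supremum and the infimum of each
$h_k$ on its quadrant pass to the limit. By Prop.~\ref{pr:Data}, $\bar x$ has the
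prescribed $M_k(N)$, hence the prescribed $\gamma_k$.
\end{proof}

\appendix
\section{Additional properties}
\subsection{Superposition}
With $h_k^-=0$, the spectral functions up to constant factors are equivalent to the
data. The triples of the form~\eqref{eq:Phi} with admissible data are closed under
multiplication. So the positive packings form a commutative semigroup. Its simplest
elements have $\varphi_k=e^{\gamma_jz}$, with three positive parameters. When these are
equal, uniqueness shows that $x$ is invariant under all permutations of $e_1,e_2,e_3$.

\subsection{Poles}
The closed discs and interstices of a positive packing cover the whole sphere. Otherwise,
send an omitted point to infinity. The triangles of centers then have angle sum $2\pi$ at
each vertex. In terms of the curvatures $\kappa$, an edge $ab$ with opposite vertices
$u,u'$ has
\[
 x=\frac{\sqrt{\kappa_a\kappa_b+(\kappa_a+\kappa_b)\kappa_u}
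 +\sqrt{\kappa_a\kappa_b+(\kappa_a+\kappa_b)\kappa_{u'}}}{\kappa_a+\kappa_b}.
\]
By Eq.~\eqref{eq:Small}, in each square of $\cQ_R$ one of the circles at $n$ and $n+d$
is much smaller than the three others. Both triangles have an angle close to $\pi$ at its
center. If it is the one at $n+d$, the squares at $n+e_1$ and $n+e_2$ are of the same
type. So for large $R$ all the squares of $\cQ_R$ have the same type.

Two of the three quadrants share their type, say those of indices $2$ and $3$. Add up the
angles at the vertices of a far portion of the band $|y_1|\le R$, of length $m\gg R$. The
total is $(4R+2)\pi m+O(R)$, and the faces inside the band contribute $4R\pi m+O(R)$. The
two adjacent strips of faces must therefore contribute about $2\pi m$. According to the
type, they contribute nearly $0$ or nearly $4\pi m$, a contradiction.

\end{document}
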